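# The Lawson surfaces minimize the Willmore energy in large genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every sufficiently large $g$ the Lawson surface $\xi_{1,g}$ is, up to Möbius transformations, the unique minimizer of the Willmore energy among closed orientable surfaces of genus $g$ in $S^3$. No symmetry is assumed. This proves Kusner's conjecture in $S^3$ for all but finitely many genera.

## 1. Introduction

The Willmore energy of a closed surface $\Sigma$ in $S^3$ is $W(\Sigma)=\int(1+H^2)$. It is Möbius invariant and equals $\int H^2$ for any compact stereographic image in $\mathbb R^3$. Let $\beta_g$ be its infimum over immersed orientable surfaces of genus $g$. Kusner [Ku] conjectured in 1989 that $\beta_g$ is attained by Lawson's minimal surface $\xi_{1,g}$.

**Theorem 1.** *There is $g_0$ such that every closed connected orientable surface of genus $g\ge g_0$ immersed in $S^3$ satisfies*
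$$W(\Sigma)\ge \operatorname{Area}(\xi_{1,g}).$$
*Equality holds only for Möbius images of $\xi_{1,g}$.*

Thus the area expansion of Heller, Heller, Traizet and Charlton [HHT2, CHHT] is the expansion of the Willmore minimum itself:
$$\beta_g=8\pi\Big(1-\frac{\log 2}{2g+2}-\frac{9\zeta(3)}{4(2g+2)^3}+O(g^{-5})\Big).$$
Theorem 1 also shows that $\xi_{1,g}$ has least area among minimal surfaces of genus $g$. Here we prove more.

**Theorem 2.** *For every $c>0$ and all $g\ge g_0(c)$, every closed connected minimal surface of genus $g$ in $S^3$ with area at most $8\pi-c/g$ is congruent to $\xi_{1,g}$.*

**Previous results.** The case $g=1$ is the Willmore conjecture, proved by Marques and Neves [MN]. To our knowledge $\beta_g$ was not known for any $g\ge2$. Kuwert, Li and Schätzle [KLS] proved $\beta_g\to8\pi$, without a rate. Kapouleas and Wiygul [KW] characterized $\xi_{1,g}$ among minimal surfaces with its symmetries. Kusner, Lü and Wang [KLW] proved the conjecture for symmetric competitors, and Kusner and Wang [KuW] proved that $\xi_{1,g}$ is a local minimizer. In large genus there are many other minimal surfaces with area below $8\pi$ [KKMS].

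Our $g_0$ is not effective. We do not treat small genus or higher codimension.

**Results used.** Besides standard varifold theory, elliptic theory and singular integrals, we use the following.

1. $\beta_g$ is attained by a smooth Willmore surface, that is, a solution of $\Delta H+|A^\circ|^2H=0$ [S1, BK]. Surfaces with $W<8\pi$ are embedded [LY].
2. For Willmore surfaces, a local bound on $|A|$ gives interior bounds on all its derivatives [KS].
3. $\operatorname{Area}(\xi_{1,g})=8\pi-4\pi\log2/(g+1)+o(1/g)$ [HHT1].
4. A connected properly embedded minimal surface in $\mathbb R^3$ with density two at infinity is a catenoid or a singly periodic Scherk surface. This is Theorem 1.1 of the recent preprint of Bi [Bi], on which our theorems therefore depend.

**Outline.** After a Möbius transformation, Willmore surfaces with $W<8\pi$ and $g\to\infty$ converge to two great spheres. If the spheres coincide, we show $8\pi-W=o(1/g)$ (§§3–5). If they are distinct, the surface is a chain of Scherk handles. Its energy is then governed by the Schwarzian action $\int(\sigma-\sigma'^2/\sigma)$ of the handle size $\sigma$, which gives the sharp constant (§6). A linear rigidity estimate, uniform in $g$, shows that a minimizer is minimal and periodic, and we then identify it (§§7–8).

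We use Almgren's Lipschitz approximation and axial test fields as in Simon [S2]. For minimal surfaces in $\mathbb R^3$, an estimate of the type of Proposition 4.1, also based on weak-type bounds, appears in [Bi], as does the invariant $\int\nu_x^2$ per unit length.

## 2. Preliminaries

We write $X$ for the position, $\nu$ for the unit normal, $\mu$ for area and $H=\frac12\operatorname{tr}A$. Thus $\int\operatorname{div}_\Sigma V=-2\int H\,V\cdot\nu$. In $\mathbb R^3$ we put $X=(x,y,z)$, $X'=(0,y,z)$ and $w=X\cdot\nu$. We usually work with sequences, suppress the index and pass to subsequences freely. Small constants $c>0$ may decrease from line to line.

An *admissible* surface is a closed connected Willmore surface in $S^3$ with $W<8\pi$, or a stereographic image of one. In $S^3$ put
$$\delta=8\pi-W,\qquad D=8\pi-\mu(\Sigma)=\delta+\int H^2 .$$
The monotonicity formula [S1] gives $\mu(B_r)\lesssim r^2$ and $\int w^2|X|^{-4}\lesssim1$. It also gives $\mu(B_r)\gtrsim r^2$ for balls centred on $\Sigma$ in which $\int H^2$ is small. Let $\varrho(X)$ be the largest $r$ with $|A|\le1/r$ on $\Sigma\cap B_r(X)$.

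### Scherk surfaces

With $\mathsf c=\cos\varphi$ and $\mathsf s=\sin\varphi$, the Scherk surface of period $2\pi$ is
$$\mathsf c^2\cosh(z/\mathsf c)-\mathsf s^2\cosh(y/\mathsf s)=\cos x .$$
Its four wings converge exponentially to the half-planes
$$\mathsf s|z|-\mathsf c|y|=\sin2\varphi\,\log\tan\varphi. \tag{2.1}$$
The symmetry planes $x\in\pi\mathbb Z$ cut it into cells. The Gauss map sends each cell conformally onto a hemisphere $\pm\nu_x>0$. As the angle between the wings tends to zero, the rescaled necks converge to catenoids.

For the surface of period $\ell$ put
$$\sigma=\kappa\ell,\qquad \kappa=-\tfrac2\pi(\mathsf c^2\log \mathsf c+\mathsf s^2\log \mathsf s)\le\tfrac{\log2}{\pi}.$$
In $\{|X'|<R\}$, per unit length of the axis, as $R\to\infty$,
$$\int(1-\nu_x^2)=4R-2\sigma+o(1),\qquad\int(1+\nu_x^2)=4R+o(1). \tag{2.2}$$
The second formula is the first variation for $V=X'$. The first integral is the flux of $\partial_x$, hence the length of the slice $x=0$. For period $2\pi$, arclength on that slice from $y=0$ is $2\operatorname{arsinh}(\mathsf s\sinh(y/2\mathsf s))$, which gives the formula. So both $\int\nu_x^2$ and the area deficit equal $\sigma$ per unit length.

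### Compactness

**Lemma 2.1.** *Suppose admissible surfaces in $\mathbb R^3$ satisfy $\int_{B_R}H^2\to0$ for every $R$. Then a subsequence converges as varifolds to a sum of at most two planes, a catenoid or a Scherk surface. Convergence is smooth near points of density one.*

*Proof.* The limit is stationary and integral. Its density at infinity is at most two, since the area in every round metric is below $8\pi$. The limit and its tangent cones are cycles mod 2 [Wh], so there are no triple junctions.

If such a cone has a point of density two other than its vertex, it splits off a line. It then consists of four balanced half-planes, hence of two planes. Otherwise it is one plane. So the limit either has a point of density two and is a sum of two planes, or is smooth by Allard's theorem. In the second case apply [Bi].

If curvature blew up near a point of density one, point-picking and [KS] would give a nonflat complete minimal surface of density one at infinity, which is impossible. ∎

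The last argument is local. It bounds the curvature of any Willmore surface that has small $\int H^2$ and is close as a varifold to a disc of multiplicity one.

**Lemma 2.2.** *Let $r\le\varrho(X_0)$. Let $V$ be a constant unit vector, or let $V=X/|X_0|$ and $r\le|X_0|/2$. Then*
$$\int_{B_{r/4}(X_0)}|A|^2\lesssim\int_{B_{r/2}(X_0)}H^2+r^{-2}(V\cdot\nu)^2 .$$

*Proof.* The function $v=V\cdot\nu$ satisfies $\Delta v+|A|^2v=-2V\cdot\nabla H+O(|H|/r)$. Multiply by $v$ times a cutoff and integrate by parts. This bounds $\int|\nabla v|^2=\int|AV^\top|^2$ by the right side. Where $|v|\le|V|/2$ we have $|A|\lesssim|AV^\top|+|H|$. Elsewhere $|A|\lesssim|v|/r$. ∎

Call $\Sigma\subset S^3$ *balanced* if it has the largest area among its Möbius images. Minimal surfaces are balanced. For a balanced surface, first variation along conformal fields gives
$$\int X=0,\qquad\int H\nu=0. \tag{2.3}$$

**Lemma 2.3.** *Admissible surfaces of genus $g\to\infty$ have balanced Möbius images, and for these $D\to0$.*

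*Proof.* Take compact images in $\mathbb R^3$, where $\int|A|^2\gtrsim g$. By the decomposition theorem of [GNY], for each $k$ there are $k$ annuli with disjoint doubles, each carrying a fraction $c/k$ of $|A|^2\mu$. Take $k\approx\sqrt g$. Then some annulus, centred at $0$ say, has $\int|A|^2\to\infty$, while $\int H^2\to0$ on its double.

If $|X||A|$ stayed bounded on an intermediate annulus, Lemma 2.2 would give $\int|A|^2\lesssim\int H^2+w^2|X|^{-4}\lesssim1$. So point-picking gives a nonflat limit in Lemma 2.1. It has density two at infinity, so suitable Möbius images in $S^3$ have area tending to $8\pi$. The maximal area is attained, because along divergent Möbius transformations the area of an embedded surface has limit superior at most $4\pi$. ∎

## 3. Surfaces close to two planes

A *pair* $\mathbf n=(n_1,n_2)$ consists of unit normals of two planes $P_1,P_2$ through $0$, possibly equal. Choose coordinates with $P_{1,2}=\{z=\pm y\tan\beta\}$ and $0\le\beta\le\pi/4$. Put
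$$\epsilon=\sin\beta,\qquad e=\min_j|\nu\times n_j|^2,\qquad\zeta=x+iy/\cos\beta .$$
The projection $\zeta$ is an isometry on both planes. The *label* of a point is an index $j$ attaining the minimum.

In this section $\Sigma$ is admissible. In a fixed large ball it is sufficiently close to $P_1+P_2$ as a varifold, and $\int(e+H^2)\lesssim E$ with $E$ small. All estimates are interior and local. Constants do not depend on $\epsilon$.

We use the following standard fact.

**(CZ)** If $\bar\partial u=\operatorname{div}F+h$ in a disc, with $F,h$ finite measures, then $u=u_0+\mathcal SF+\mathcal Ch$ in a smaller disc. Here $u_0$ is holomorphic and bounded by $C(\|u\|_1+\|F\|_1+\|h\|_1)$. The Cauchy transform $\mathcal C$ maps measures to $L^{3/2}$ and $L^2$ to $L^4$. The singular integral $\mathcal S$ is bounded on $L^2$ and from measures to $L^{1,\infty}$. So is $F\mapsto(\mathcal SF)^*$, where $u^*=\sup_t|\phi_t*u|$ for a fixed nonnegative mollifier $\phi$.

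**Lemma 3.1.** *For small $\eta>0$ there are uniformly Lipschitz functions $z^+\ge z^-$ of $\zeta$ and a set $Z$ with the following properties. Over the complement of $Z$, the surface consists of the two graphs and $e\le\eta$. Moreover*
$$b:=|Z|+\mu(\zeta^{-1}Z)\lesssim\mu\{e>\eta\}.$$

*Proof.* It suffices to treat one fixed small $\eta$. For smaller values, add the projection of $\{e>\eta\}$ to $Z$. Let $Z_0$ be the set where the maximal function of $\zeta_*(\mu\llcorner\{e>\eta\})$ exceeds $\eta$.

Descend through dyadic discs about a point, until the average of this measure first exceeds $\eta$. By Lemma 2.1 and induction, over each such disc the rescaled surface is close to a sum of planes, each parallel to $P_1$ or $P_2$. The total multiplicity is inherited from the previous scale, so it is two. At radius $s$ the heights of the planes change by $O(s)$.

Summing over scales shows that off $Z_0$ there are exactly two heights, and that they are Lipschitz. Extend them. A Vitali covering by the stopping discs bounds $|Z_0|+\mu(\zeta^{-1}Z_0)$. ∎

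**Lemma 3.2.** *Let $E\to0$. Suppose that (i) $\epsilon=0$, or (ii) $\int(V\cdot\nu)^2=o(E)$ for a fixed smooth nowhere vanishing field $V$. Then $\mu\{e>\eta\}=o(E)$ for every $\eta>0$.*

*Proof.* Fix $\eta'>0$ and take $\lambda\ll\eta$. About each point of $\{e>\eta\}$ take the largest ball $B_s$ with $\int_{B_s}e=\lambda s^2$. Any limit of rescalings of these balls satisfies $\int_{B_R}e\le\lambda R^2$ for $R\ge1$. Planes of such a limit that meet $\bar B_1$ have $e<\eta$.

In case (ii), $V\cdot\nu$ cannot vanish on an open subset of a nonflat limit. Hence
$$\mu(\{e>\eta\}\cap B_s)\le\eta'\lambda s^2+C_{\eta',\lambda}\int_{B_s}(V\cdot\nu)^2 .$$

In case (i) this holds without the last term once $\lambda$ is small. Indeed, a nonflat limit is a catenoid or a Scherk surface with ends of slope $O(\sqrt\lambda)$. Its set $\{e\ge\eta\}$ lies within $C_\eta t$ of its necks, where $t\lesssim\sqrt\lambda$ is the neck size. Given $L$, for small $\lambda$ the balls of radius $Lt$ about the necks are disjoint, and each carries $\int e\gtrsim t^2\log L$. So $\{e\ge\eta\}\cap \bar B_1$ has area at most $C_\eta\lambda/\log L$.

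Sum over a Besicovitch covering and let $\eta'\to0$. ∎

### The equations

Put
$$G^\pm=2\partial_\zeta z^\pm,\qquad M=G^++G^-,\qquad\Psi=(G^+)^2+(G^-)^2+2\epsilon^2 .$$
On the planes, $G=\mp i\epsilon$. Off $Z$ let $\hat e$ and $\hat H$ be the sums of $e$ and $|H|$ over the two sheets, and put $\hat e=1$ on $Z$. Let $Y$ be the set where both sheets have the same label.

Consider a sheet with real gradient $p$ in the coordinate $\zeta$. Its metric $\gamma$ satisfies
$$\gamma_{11}-\gamma_{22}-2i\gamma_{12}=\Phi:=G^2+\epsilon^2,\qquad\det\gamma=\cos^2\!\beta\,(1+p_1^2)+p_2^2=1+O(|\Phi|).$$
So $\sqrt{\det\gamma}\,\gamma^{-1}$ is the identity minus the trace-free part of $\gamma$, up to $O(|\Phi|^2)=O(\epsilon^2e+e^2)$. Also
$$\sqrt{\det\gamma}\,\gamma^{-1}p=\cos^2\!\beta\;p\pm(0,\epsilon^3)+O(e)=p+O(\sqrt e),$$
with the sign given by the label. Pushing $\Delta X=2H\nu$ forward by $\zeta$ therefore gives
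$$\bar\partial\Psi=\operatorname{div}F_1+h_1,\qquad|F_1|\lesssim\epsilon^2\hat e+\hat e^2,\quad|h_1|\lesssim\hat H(\epsilon+\sqrt{\hat e}), \tag{3.1}$$
$$\bar\partial M=\operatorname{div}F_2+h_2,\qquad|F_2|\lesssim\hat e+\epsilon^31_Y,\quad|h_2|\lesssim\hat H. \tag{3.2}$$
Equation (3.2) also holds with $|F_2|\lesssim\sqrt{\hat e}$. These bounds are valid off $Z$. On $Z$ the $F_i,h_i$ have mass $\lesssim b+\sqrt{bE}$.

Let $Z'$ be the set where the maximal function of $\hat e+(\zeta_*\mu)\llcorner Z$ exceeds $\eta_1\epsilon^2$, for a small constant $\eta_1$. Then
$$\epsilon^2|Z'|\lesssim b+\int_{\{\hat e>\eta_1\epsilon^2/2\}}\hat e. \tag{3.3}$$

**Lemma 3.3.** *If $b\lesssim E\ll\epsilon^2$, one of the following holds almost everywhere off $Z'$.*

*(A) Both sheets have one fixed label $j$. In this case $\int|\nu\times n_j|^2\lesssim E$.*

*(B) The sheets have different labels, and the height $z^j$ of the sheet labelled $j$ is $C\epsilon$-Lipschitz.*

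*Proof.* Rescale a disc centred off $Z'$ to unit size. By (CZ) and the second form of (3.2), $M/\epsilon$ is close in measure to a bounded holomorphic function. It is also close to the set $\{0,\pm2i\}$, hence to one of these constants. The constant is the same at consecutive scales, and at the top scale it does not depend on the centre. Lebesgue differentiation gives the alternative. The bound in (A) follows from (3.3).

In case (B), $z^\pm$ are $C\epsilon$-Lipschitz off $Z'$ by the maximal function bound. Take $\zeta,\zeta'\notin Z'$ at distance $s$. If $(z^+-z^-)(\zeta)\le L\epsilon s$, the Lipschitz bound for $z^j$ follows.

Otherwise multiply the vertical test field by a function of $z$ that rises from 0 to 1 across the middle third of the gap. By the Poincaré inequality this isolates the top sheet outside a fraction $O(1/L)$ of the disc of radius $4s$. We get (3.2) for $G^+$ alone, with rescaled right side of size $O(\epsilon(L^{-1/2}+\eta_1^{1/2}))$. The same holds on all smaller discs about $\zeta$ and $\zeta'$. For large $L$, the argument of the first paragraph shows that the top sheet has the same label at $\zeta$ and $\zeta'$. ∎

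**Lemma 3.4.** *Let $E\to0$ and $\int(V\cdot\nu)^2=o(E)$, where $V=\partial_x$, or $V=X$ and we stay away from $0$. Then $e/E$ is uniformly integrable.*

*Proof.* In case (A) replace the pair by $(n_j,n_j)$, which increases $e$. So either $\epsilon^2\lesssim E$, or $E=o(\epsilon^2)$ and (B) holds. By Lemma 3.2 we can let $\eta\to0$ so slowly that $b=o(E)$. Then $\epsilon^6|Y|=o(E)$ by (3.3).

Put $\bar\epsilon=\epsilon+\sqrt E$. With subscripts indicating the norm, (CZ) gives
$$\begin{aligned}M&=O_4(\sqrt E)+o_2(\sqrt E)+o_{1,\infty}(E),\\ \Psi,\ \Psi^*&=O_4(\bar\epsilon\sqrt E)+O_{3/2}(E)+o_2(\epsilon^2\sqrt E)+o_{1,\infty}(E).\end{aligned} \tag{3.4}$$

*Large values.* Work on a small disc, and let $v\in\mathbb C$ be the unit direction of $V$ at its centre. If $V=X$, then $|\operatorname{Re}(vG)|\le|G|/10+C(|z|+|w|)$ off $Z$. If $V=\partial_x$, then $|\operatorname{Re}(vG)|\lesssim|\nu_x|$. Since $\operatorname{Re}(v^2G^2)=2(\operatorname{Re}vG)^2-|G|^2$, we obtain
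$$\hat e\le-C\operatorname{Re}(v^2\Psi)+C'\epsilon^2+q,\qquad q=o_1(E)+O_2(E). \tag{3.5}$$
The term $O_2(E)$ occurs for $V=X$ and is a multiple of $\sum(|z^\pm|-C\epsilon)_+^2$. To bound it, note that $|z|\lesssim|w|+\epsilon+\sqrt e$. Hence $|z|+|G|\lesssim|w|+\sqrt e$ where $|z|>C\epsilon$, and Sobolev's inequality applies.

Take the Calderón–Zygmund cubes of $\hat e$ at level $\Lambda=L\bar\epsilon^2$, with $L$ large. Mollifying (3.5) at the scale of each cube shows that the cubes lie in $\{\Psi^*+q^*>c\Lambda\}$. By (3.4),
$$\int_{\{\hat e>\Lambda\}}\hat e\le4\Lambda\,|\{\Psi^*+q^*>c\Lambda\}|\le(CL^{-1/2}+o(1))E .$$

*Moderate values.* It remains to treat $\min(\hat e,\Lambda)/E$ for fixed $L$. It is bounded if $\epsilon^2\lesssim E$. Otherwise use the identity
$$(G^+-G^-)^2=2\Psi-4\epsilon^2-M^2. \tag{3.6}$$
It gives $\hat e\lesssim|M|^2+\min(|\Psi|,|\Psi|^2/\epsilon^2)$ off $Z$. The $O$-terms of (3.4) contribute uniformly integrable functions, and the $o_2$-terms contribute $o(E)$. After truncation the last terms also contribute $o(E)$, because $\int\min(|u|,t)^2\le2t\|u\|_{1,\infty}$. ∎

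### An area identity

Put
$$E'=\int_{B_4}(X'\cdot\nu)^2+|X'|^2\nu_x^2,\qquad I=\int_{B_4}\nu_x^2+w^2+H^2 .$$
Note that $E'\lesssim I$.

**Lemma 3.5.** *Let $\phi$ be a smooth function supported in $B_2$ and depending only on $x$ and $t=|X'|$. Then*
$$\int\phi\,(1+\nu_x^2)=\int_{P_1+P_2}\phi+O(\sqrt{E'I}),\qquad\Big|\int\phi_x\nu_x^2\Big|\lesssim\sqrt{E'I}+\int|\phi H\nu_x| .$$

*Proof.* Let $\phi_0=k(t)\int_0^\infty\phi\,dt$, where $k$ is a unit bump in $(1,2)$. Put $f=t^{-1}\int_0^t(\phi-\phi_0)$. Then $f=\phi+O(t^2)$, and
$$\operatorname{div}_\Sigma(fX')=\phi-\phi_0+f\nu_x^2-(X'\cdot\nu)\big(f_x\nu_x+t^{-1}f_t\,X'\cdot\nu\big).$$
So for the first formula it suffices to evaluate $\int\phi_0$.

Let $m$ be the image of $\mu$ in the $(x,t)$ half-plane, restricted to $t>1/2$. First variation along axially symmetric fields gives $|\int\operatorname{div}V\,dm|\lesssim\sqrt{E'I}\,\|V\|_{C^1}$. By (CZ) there is a constant $m_0$ such that $m-m_0=O(\sqrt{E'I})$, both against $\phi_0$ and pointwise on most of the domain. On the other hand, $m$ exceeds the integer-valued multiplicity of the projection by a measure of mass $O(E')$. So $m_0$ is within $O(\sqrt{E'I})$ of an integer, which must be 4.

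For the second formula, apply the first to $\phi_x$ and subtract the first variation along $\phi\,\partial_x$. ∎

## 4. Excess and area deficit

For a pair of great spheres through $p\in S^3$ with normals $n_j$, define the *excess* $E(\mathbf n)=\int\min_j|\nu\wedge n_j|^2$. In the stereographic charts centred at $\pm p$ the spheres are planes through $0$. On bounded sets of these charts the integrand is comparable to $e+w^2$, and the Euclidean and spherical mean curvatures agree up to a bounded factor and $O(w)$. Put
$$a=\int(\nu\cdot p)^2+H^2\big(1-(X\cdot p)^2\big).$$

**Proposition 4.1.** *Let $\Sigma\subset S^3$ be admissible.*

*(a) If $\Sigma$ is close as a varifold to the spheres of $\mathbf n$ and $D$ is small, then $D\lesssim E(\mathbf n)$.*

*(b) If $a+D$ is small, there is such a pair with $E(\mathbf n)\lesssim a$.*

*Proof.* (a) Lemma 3.5 in the two charts gives $D\lesssim\sqrt{E(E+\int H^2)}$, and $\int H^2\le D$.

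(b) Consider a sequence with $a+D\to0$. Then $\int H^2\to0$, and the limit is a suspension of mass $8\pi$. By Lemma 2.1 it is a pair $\mathbf n^0$ through $p$. Minimize $E(\mathbf n)$ subject to
$$\max_j|n_j-n_j^0|+E(\mathbf n)^{1/4}\le\eta_2,$$
where $\eta_2\to0$ slowly. Call the minimum $E$, and suppose $a=o(E)$. We will find a competitor with excess $o(E)$.

By (a), $\int H^2\lesssim E$. On bounded sets of either chart, $\int(w^2+|X|^2H^2)=o(E)$. If alternative (A) holds, replace $\mathbf n$ by $(n_j,n_j)$.

By (3.1), (3.2), Lemma 3.2 and (CZ), the functions $M/\sqrt E$ and $\Psi/(\bar\epsilon\sqrt E)$ converge on $\mathbb C\setminus0$, in measure and in distributions, to holomorphic functions $M_\infty,\Psi_\infty$. These are integrable near $0$ by Fatou's lemma. We claim that both are constant.

Write $\zeta=te^{i\alpha}$. Then $z^\pm-t\partial_tz^\pm=o_2(\sqrt E)$. So the limit of $(z^++z^-)/\sqrt E$ is harmonic and homogeneous of degree one, and $M_\infty$ is constant. Next put $Q=(z^+)^2+(z^-)^2-2\epsilon^2(\operatorname{Im}\zeta)^2$. Then
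$$\operatorname{Im}(\zeta^2\Psi)=-\partial_\alpha Q+o_1(\bar\epsilon\sqrt E),\qquad t\partial_tQ=2Q+o_1(\bar\epsilon\sqrt E).$$
So $\operatorname{Im}(\zeta^2\Psi_\infty)$ is homogeneous of degree two. Hence $\Psi_\infty=c_1+c_2\zeta^{-2}$, and integrability gives $c_2=0$.

By (3.6), the unordered pair $\{G^+,G^-\}$ is constant up to $o(\sqrt E)$ in measure. Move the normals by $O(\sqrt E)$ accordingly. By Lemma 3.4, the new pair has $\int e=o(E)$ on compact sets avoiding $0$.

It remains to exclude concentration at $\pm p$. For the new axis we have $E'=o(E)$. The second formula of Lemma 3.5, with $\phi=x$ near $0$, gives $\int_{B_1}\nu_x^2=o(E)$. Now Lemma 3.4 with $V=\partial_x$ excludes concentration at $p$, and likewise at $-p$. The new pair has excess $o(E)$ and satisfies the constraint, a contradiction. ∎

From now on $\Sigma$ is balanced with $D$ small, and $p\in\Sigma$. In the chart centred at $p$, let $\Sigma_r\subset S^3$ correspond to $\Sigma/r$. Write $D(r)$ and $a(r)$ for its quantities, so that $D(r)\ge D(1)$. In Euclidean terms put
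$$h_r=H+\frac{2w}{r^2+|X|^2},\qquad q_r=\frac{4r^2|X|^2}{(r^2+|X|^2)^2}.$$
Then
$$D(r)=\delta+\int h_r^2,\qquad a(r)=\int(r\partial_rh_r)^2+q_rh_r^2 .$$
At each point $h_r$ is monotone in $r$. Also $|r\partial_rh_r|$ changes by a bounded factor when $r$ is halved, and $\int q_r\,dr/r=2$. Hence, for $r\le1/2$ and $r\le s\le1$,
$$D(s)\le2D(r),\qquad a(s)+\int_r^1a(t)\frac{dt}t\lesssim D(r). \tag{4.1}$$

Fix a small $\eta_0$, and let $\rho=\rho(p)$ be the largest $r\le1$ with $D(r)=\eta_0$. For unit $n\perp p$ put $\mathcal E_n(r)=\int_{\Sigma_r}(X\cdot n)^2$, and let $\epsilon_0^2=\min_n\mathcal E_n(1)$.

**Proposition 4.2.** *We have $|A|(p)\lesssim1/\rho$. There is $\gamma\in(0,1)$ such that the following hold for $\rho\le r\le1/2$ and $r\le s\le1$.*

*(a) $\Sigma_s$ has a nearby pair of excess $\lesssim D(r)$.*

*(b) $D(r)\gtrsim(s/r)^\gamma D(s)$ and $|rD'(r)|\lesssim D(r)$.*

*(c) $|\mathcal E_n(r)^{1/2}-\mathcal E_n(1)^{1/2}|\lesssim D(r)^{1/2}$.*

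*(d) In the chart, for fixed $L$, $\int_{B_{Lr}}w^2\lesssim r^4D(r)$ and $\int_{B_{Lr}}H^2\lesssim r^\gamma D(r)$.*

*Proof.* Proposition 4.1 and (4.1) give (a) and $D(s)\lesssim a(s)$. Thus $\int_r^1D\,dt/t\lesssim D(r)$, which integrates to the growth in (b). Also $|rD'|\le2\sqrt{Da}$.

First variation along the dilation gives
$$|r\mathcal E_n'|\lesssim\sqrt{\mathcal E_na}+\sup(X\cdot n)^2\sqrt{Da}.$$
The lower area bound gives $\sup(X\cdot n)^4\lesssim\mathcal E_n$. Integrating with (b) proves (c). Part (d) follows from $a(r)\lesssim D(r)$, from $H=h_1+O(w)$ and from (b).

Finally suppose $\rho|A|(p)\to\infty$ along a sequence with $D(1)\to0$. Choose $r\le\rho$ with $r\to0$ and $r|A|(p)\to\infty$. By Lemma 2.1, $\Sigma/r$ converges to two planes through $0$. Then $D(r)\to0$, contradicting $\eta_0=D(\rho)\le2D(r)$. ∎

If $g\to\infty$, then $\max|A|\to\infty$. The last argument and (4.1) give $a(1)\to0$ at a point of maximal curvature. Therefore *balanced admissible surfaces with $g\to\infty$ subconverge to a sum of two great spheres.*

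## 5. The sharp rate of growth

We now improve $\gamma$ to 1, uniformly in the angle. Put $\alpha=\gamma/3$.

**Lemma 5.1.** *Suppose $r\ge\rho$, $D(r)\le\epsilon_0^{2+\alpha}$, and $D(r)+r$ is small. Put $\theta=(D(r)+r)^c$. Then $\Sigma/r$ has a pair with the following properties.*

*(i) In $B_5\cap\{|X'|>\theta^2\}$ the surface consists of four graphs over the half-planes, with $|\nu\times n_j|\lesssim\theta\sqrt{D(r)}$.*

*(ii) $I\lesssim D(r)$, and $E'\lesssim\theta D(r)+(s/r)^2D(s)$ whenever $\max(\rho,\theta r)\le s\le r$.*

*Proof.* Write $D=D(r)$. Work first on $\Sigma/R$, where $R=r/\theta$, with the pair of Proposition 4.2(a). By 4.2(c), $\min_n\mathcal E_n(R)\gtrsim\epsilon_0^2\gg D$. So $\epsilon\gtrsim\epsilon_0$, and alternative (B) holds. For small $c$,
$$\vartheta:=\sqrt D/\epsilon+R^{\gamma/2}\le\theta^{100}.$$
Put $t=\theta^{10}$.

*The sheets separate.* Let $u=(\operatorname{dist}(X,P_1\cup P_2)-\epsilon\theta t)_+$. At a point with label $j$ we have $|X\cdot n_j|\lesssim|w|+\sqrt e$. So on the support of $u$,
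$$|\nabla u|\lesssim\epsilon+\sqrt e\lesssim(|w|+\sqrt e)/(\theta t).$$
The Michael–Simon inequality gives $\|u\|_q\le C_q\sqrt D/(\theta t)$ for every $q<\infty$. The lower area bound gives $\sup u^{q+2}\le C_q\|u\|_q^q$. Since $\epsilon\gtrsim D^{1/(2+\alpha)}$, taking $q$ large and then $c$ small yields $u\le\epsilon\theta t$.

So in $\{|X'|>t/2\}$ the parts of $\Sigma$ near $P_1$ and near $P_2$ are disjoint. By (B), outside a set of area $O(D/\epsilon^2t^2)\ll t^2$, each fibre of $\zeta$ has one point in each part. By the remark after Lemma 2.1, the parts are smooth graphs in $\{|X'|>t\}$. Interior estimates give $|A|\lesssim\sqrt D/t^2$ there.

*The gradients are almost holomorphic.* Write $G=\mp i\epsilon+\xi^j$ on the sheet labelled $j$. Off $Z'$,
$$\xi^1+\xi^2=M,\qquad-2i\epsilon(\xi^1-\xi^2)=\Psi+O(\hat e).$$
By (3.1), (3.2) and 4.2(d), there are holomorphic $\xi_0^j=O(\sqrt D)$ with $\|\xi^j-\xi_0^j\|_{1,\infty}\lesssim\vartheta\sqrt D$ off $Z'$. Thus $|\xi^j-\xi^j_0|\le\sqrt{\vartheta D}$ outside a set of area $O(\sqrt\vartheta)$. The curvature bound then gives $|\xi^j-\xi_0^j|\lesssim\vartheta^{1/4}t^{-2}\sqrt D$ everywhere on the graphs.

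Tilt the planes by $\xi_0^j(0)$. The axis turns by $O(\vartheta)$, and (i) follows on $B_{5\theta}$. Comparing normals on the four graphs, the new pair is within $O(\sqrt D)$ of the pair of 4.2(a) at scale $r$. Hence $I\lesssim D$.

*The bound on $E'$.* By (B) and (3.3), the function $X\cdot n_j$ on the sheet labelled $j$ extends from the complement of $Z'$ with $H^1$-norm $O(\sqrt D)$. So its $L^4$-norm is $O(\sqrt D)$. The part of $\Sigma$ over $Z'$ has area $O(D/\epsilon^2)$, and $|X\cdot n_j|\lesssim\epsilon t$ in the tube $|X'|\le2t$. Also
$$X'\cdot\nu=\pm X\cdot n_j+O(|X'|\,|\nu\times n_j|).$$
So the tube contributes $O(t^{1/2}D)$. After rescaling to scale $r$ this is $O(\theta D)$.

On each graph, at scale $r$, the function $X\cdot n_j$ is constant up to $O(\theta\sqrt D)$. It equals $\pm w$ up to the same error. By 4.2(d) at scale $s$, the constant is $O((s/r)\sqrt{D(s)}+\theta\sqrt D)$. This proves (ii). ∎

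Fix a smooth nonincreasing $\chi$, equal to 1 near $0$ and to $0$ beyond $3/2$, with $\chi'<0$ on $[1/2,1]$. Put
$$T(r)=\frac1r\Big(\int_{P_1+P_2}-\int_\Sigma\Big)\chi(|X|/r).$$
This does not depend on the planes.

**Proposition 5.2.** *Suppose $\rho\le r_1\le1/2$ and $D\le\epsilon_0^{2+\alpha}$ on $(r_1,1/2]$. Then $rD(r)\lesssim r_1D(r_1)$ on $[r_1,1/2]$. Wherever $\omega(r)=(r_1/r+r)^c$ is small,*
$$r|T'(r)|+\Big|T(r)-\frac1r\int\chi(|X|/r)\,\nu_x^2\Big|\lesssim\omega(r)\,r_1D(r_1), \tag{5.1}$$
*where $x$ is the axis given by Lemma 5.1.*

*Proof.* Rescale $r$ to 1, and put $\mathsf e=\big((E'+\int_{B_4}H^2)\,D(r)\big)^{1/2}$. Lemma 3.5 gives $T=\int\chi\nu_x^2+O(\mathsf e)$. Use first variation along $\chi X$, then $w=x\nu_x+X'\cdot\nu$, then Lemma 3.5 again:
$$T'=T+\int\frac{\chi'w^2}{|X|}+O(\mathsf e)=\int\partial_x(x\chi)\,\nu_x^2+O(\mathsf e)=O(\mathsf e). \tag{5.2}$$

Take $L$ large, and let $S$ be the supremum of $rD(r)$ on $[r_1,1/L]$. Lemma 5.1 with $s=\max(r_1,\theta r)$, together with 4.2(b) and (d), gives $r\mathsf e\lesssim\omega(r)S$ on $[Lr_1,1/L]$. Integrate (5.2) from $Lr_1$ and use its first equality. On that interval we get
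$$r^{-3}\int_{r/2<|X|<r}w^2\le S':=C_Lr_1D(r_1)+CL^{-c}S .$$
By 4.2(b) and (d), the same bound holds for the whole ball of radius $Lr_1$. Comparing $h_r$ with $h_{1/L}$ now gives
$$D(r)\lesssim D(1/L)+\int_{B_{1/L}}\frac{w^2}{(r^2+|X|^2)^2}\lesssim D(1/L)+\frac{S'}r .$$
By 4.2(b), the first term is absorbed for $r\le c/L$, and the remaining scales cost only a constant factor. So $S\lesssim S'$ with a constant independent of $L$. Taking $L$ large gives $S\lesssim r_1D(r_1)$, and (5.1) follows. ∎

**Proposition 5.3.** *If $\rho\le s\le r\le1/2$ and $D(r)\ge\epsilon_0^2$, then $D(s)\gtrsim(r/s)^{3/2}D(r)$.*

*Proof.* By compactness, iteration and 4.2(b), it suffices to prove the following. Along any sequence with $r\to0$, $D(r)\to0$ and $\epsilon_0^2\le2D(r)$, there is a fixed $\theta<1/2$ with $D(\theta r)\ge\theta^{-3/2}D(r)$.

Let $n$ attain $\epsilon_0$. By 4.2(c), $\mathcal E_n\lesssim D$ at the scales $\theta r$. Integrating $\Delta(X\cdot n)^2$ shows that the pair $(n,n)$ has excess $\lesssim\mathcal E_n+\sqrt{\mathcal E_nD}$. So Proposition 4.1(a) gives $D\approx\mathcal E_n$ at these scales.

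Apply §3 to $\Sigma/r$ with $\epsilon=0$ and $E=D(r)$. Here $\int H^2=o(E)$, and $b=o(E)$ by Lemma 3.2(i). So $M/\sqrt E$ and $\Psi/E$ converge in measure to holomorphic functions. By (3.6), the limits $u^\pm$ of $z^\pm/\sqrt E$ are Lipschitz on the unit disc. Moreover
$$\lim\frac{\mathcal E_n(\theta r)}{D(r)}=\sum_\pm\int_{|\zeta|<1}(u^\pm)^2\Big(\frac{2\theta}{\theta^2+|\zeta|^2}\Big)^4+O(\theta^4).$$
If $u^+(0)=u^-(0)=0$, this stays bounded as $\theta\to0$, contradicting 4.2(b). So it grows like $\theta^{-2}$. ∎

**Proposition 5.4.** *If balanced admissible surfaces with $g\to\infty$ converge to a double great sphere, then $gD\to0$. In particular $g\delta\to0$.*

*Proof.* Here $\epsilon_0\to0$ uniformly in $p\in\Sigma$. Descending from $1/2$, let $r_1$ and $r_2$ be the first scales with $D\ge\epsilon_0^{2+\alpha}$ and $D\ge\epsilon_0^2$. As in the last proof $D(1/2)\lesssim\epsilon_0^2$, so $D(r_2)\approx\epsilon_0^2$.

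Proposition 4.2(b) gives $r_1/r_2\lesssim\epsilon_0^{-1/3}$, and Proposition 5.3 gives $r_2/\rho\lesssim\epsilon_0^{-4/3}$. By Proposition 5.2,
$$D\le D(1/2)\lesssim r_1\epsilon_0^2\lesssim\epsilon_0^{1/3}\rho(p).$$
So $D(1/2)\le\eta\,\rho(p)$ with $\eta\to0$ independent of $p$.

Let $\Omega_j=\{2^{-j-1}<\varrho\le2^{-j}\}$ for large $j$. Near each of its points lies a point $p$ with $|A|(p)\gtrsim2^j$, and hence $\rho(p)\lesssim2^{-j}$. Thus $\Omega_j$ is empty unless $2^j\lesssim\eta/D$.

Cover $\Omega_j$ by boundedly many unit balls of charts centred at such points. In each of them $\int(\nu_x^2+H^2)\lesssim D(1/2)\lesssim\eta2^{-j}$. Lemma 2.2 gives $\int_{\Omega_j}|A|^2\lesssim\eta2^j$. Summing and using Gauss–Bonnet, $g\lesssim1+\eta^2/D$. ∎

## 6. The chain of handles

From now on balanced admissible surfaces with $g\to\infty$ converge to two *distinct* great spheres. Constants may depend on their angle. Since $\epsilon_0\gtrsim1$, Proposition 5.2 gives $D(r)\lesssim\rho/r$ for $\rho\le r\le 1/2$.

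By Lemma 5.1(i), the pairs at scales $r$ and $2r$ differ by $O(\omega(r)\sqrt{\rho/r})$. Summing, the pair at scale $r$ differs from the pair at scale 1 by the same order. In particular:

$(\ast)$ *For $\rho\ll r\ll1$, the surface $\Sigma/r$ converges to the tangent planes of the two spheres, smoothly away from their common line.*

Call $p$ *curved* if $\varrho(p)\to0$ and $|A|(p)\varrho(p)\gtrsim1$. Points of maximal curvature are curved. The blow-up at a curved point is nonflat, so $\rho\approx\varrho$. By Lemma 2.1 and $(\ast)$, it is a Scherk surface whose wings are parallel to the two tangent planes.

Moving one period along its axis gives another curved point. Continuing, we follow a chain of handles around the circle of intersection. Given any curved point, apply $(\ast)$ at a point of the chain with nearly the same position along the circle. This shows that the curved point lies on the chain. So the chain closes after one turn.

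By Lemma 5.1, the rest of $\Sigma$ consists of four graphical discs, the *wings*. If the chain has $m$ periods, the Euler characteristic is $4-2m$, so $m=g+1$.

Choose one *node* $p$ in each period, corresponding to a fixed point of the slice $x=\pi/4$ of the model. Let $\ell_p$ be the period there and $\ell=\max\ell_p$. Let $d$ be $\ell$ plus the distance to the nodes.

Take great spheres $S_1,S_2$ from the pair at scale 1 at some node. They meet in a circle $C=\{x_3=x_4=0\}$. The wings are graphs of functions $f_j$ over $S_j$. By the inverse function theorem we can move the spheres by $O(\sqrt\ell)$ so that
$$\int_{S_j}\eta_*f_jX=0. \tag{6.1}$$
Here $\eta_*\ge0$ is a fixed nonzero smooth function of the distance to $C$, vanishing near $C$.

The pairs at scale 1 of all nodes agree up to $O(\sqrt\ell)$. So Lemma 5.1 and interior estimates give, on the wings of $S_j$,
$$|\nu\wedge n_j|+d|A|\lesssim\sqrt{\ell/d}\,(\ell/d+d)^c. \tag{6.2}$$

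Let $s=\arg(x_1+ix_2)$, $K=x_1\partial_2-x_2\partial_1$ and $v_0=K\cdot\nu$. We claim that *$\kappa\ell_p/\ell$ converges uniformly to a positive continuous function $\sigma(s)$.*

To see this, evaluate $T$ at a large multiple of $\ell_p$ by (2.2), and integrate (5.1) up to a small fixed $r$. Up to $O(r^c)+o(1)$, this expresses $\kappa\ell_p/\ell$ as a mollification at scale $r$ of the bounded measure $v_0^2\mu/\ell$. This gives uniform convergence and continuity. In particular there are $\gtrsim1/\ell$ handles of size $\approx\ell$, so every pair has excess $\gtrsim\ell$. The pair at $p$ has excess $\lesssim\ell_p$, so $\sigma>0$.

Consequently
$$m\ell\to\kappa\int_C\frac{ds}\sigma,\qquad D\lesssim\ell. \tag{6.3}$$

**Proposition 6.1.** *We have $\limsup m\delta\le4\pi^2\kappa\le4\pi\log2$. Suppose that $m\delta\to4\pi\log2$, or that the surfaces are minimal. Then the sequence is* uniform, *meaning that*
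$$\ell_p=(1+o(1))\,2\pi/m,\qquad\int H^2=o(\ell),$$
*and that (6.2) holds with right side*
$$\tau=(\ell/d)^{1/2+c}+o(1)\sqrt\ell\,d^{\,c-1/2}.$$

*Proof.* Remove the tube $d<L\ell$, where $L\to\infty$ slowly. Join opposite wings by linear interpolation. This gives closed graphs $S_j'$ of functions $f_j$ with Lipschitz constants $o(1)$. By (6.2), $f_j/\sqrt\ell\to\phi_j$ strongly in $H^1(S_j)$ and smoothly away from $C$.

Let $h_j\in L^2$ be the limit of $H/\sqrt\ell$ on the wings of $S_j$, oriented by $n_j$. Let $B$ be the mass on $C$ of the limit of $H^2\mu/\ell$.

The surfaces $\Sigma$ and $S_1'+S_2'$ differ in area $O(L\ell)=o(\sqrt\ell)$. Divide the first variation formula by $\sqrt\ell$. The components $V\cdot n_1$ and $V\cdot n_2$ can be chosen independently near $C$. We get $(\Delta+2)\phi_j=2h_j$ on all of $S_j$.

Next take $V=\chi K$, where $\chi(x_1,x_2)$ depends only on $s$ near $C$. This field is tangent to both spheres. So the first variation of $S_j'$ is quadratic in $f_j$ to leading order. Divided by $\ell$, it tends to $2\int h_j\,V\phi_j$, which is also the contribution of the wings to $-2\ell^{-1}\int HV\cdot\nu$.

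By (2.2), the first variations of $\Sigma$ and $S_1'+S_2'$ differ by $-2\ell\int\sigma\chi'+o(\ell)$. The part on $C$ of the limit of $v_0^2\mu/\ell$ is $\sigma\,ds$. Cauchy–Schwarz gives $|\int\sigma\chi'|^2\le B\int\sigma\chi^2$. Hence
$$\int\sigma'^2/\sigma\le B .$$

Computing the area with (2.2) in the same way,
$$\lim\frac\delta\ell=\int\sigma-B-\sum_j\int\Big(\tfrac12|\nabla\phi_j|^2-\phi_j^2+h_j^2\Big).$$
Each integral in the sum equals $\frac14\int\Delta\phi_j(\Delta+2)\phi_j\ge0$. So with $u=\sqrt\sigma$ the limit is at most $\int(u^2-4u'^2)$.

We now use a substitution from [BL]. Put $J=\int_Cu^{-2}$. The function $U=u\exp(i\pi J^{-1}\int_0^su^{-2})$ is $2\pi$-antiperiodic, so $\int|U'|^2\ge\frac14\int|U|^2$. That is,
$$\int(u^2-4u'^2)\le4\pi^2/J .$$
With (6.3) this proves the inequality.

In the case of equality, $U$ is a combination of $e^{\pm is/2}$. So $\sigma$ is a combination of $1,\cos s,\sin s$. Also $B=\int\sigma'^2/\sigma$, and each $\phi_j$ is a constant plus a linear function.

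The condition $\int X=0$ at order $\sqrt\ell$ gives $\int\phi_j=0$, and then (6.1) gives $\phi_j=0$. At order $\ell$ the same condition gives $\int\sigma e^{is}=0$. So $\sigma$ is constant and $B=0$.

For minimal surfaces $B=h_j=0$, and the same conclusions follow directly. Finally, $\phi_j=0$ improves (6.2) to $\tau$, after decreasing $c$. ∎

The constant $4\pi^2\kappa$ agrees with the first-order energy deficit of the constant mean curvature surfaces in [HHT2].

## 7. Linear rigidity

Write $[u,v]=u*dv-v*du$. On a Scherk surface, the flux of $[\nu_x,X\cdot\nu]$ through a slice is $-2\sigma$. Indeed, on the slice $x=0$, with unit tangent $\mathbf t$, it equals $-\int X\cdot\mathbf t'$. Integrate by parts and use (2.2).

The next proof uses the decomposition into hemispheres of Montiel and Ros [MR].

**Lemma 7.1.** *Let $\psi$ be a Jacobi field of polynomial growth on a Scherk surface. Suppose it has finite Dirichlet energy on each cell and is $o(x^2)$ at bounded distance from the axis. Then $\psi=\mathbf a\cdot\nu+b\,X\cdot\nu$ with constants $\mathbf a,b$.*

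*Proof.* Identify the $j$-th cell with a hemisphere. Its index form becomes $Q_j(u)=\int|\nabla u|^2-2u^2$. Suppose $u$ has mean zero on the equator. Its rotationally symmetric part then satisfies a Dirichlet condition, and the other modes have Neumann eigenvalues at least 2. Hence
$$Q_j(u)\gtrsim\min_{\mathbf a}\|u-\mathbf a\cdot\nu\|_{H^1}^2. \tag{7.1}$$
By Green's formula with $\nu_x$, every Jacobi field of polynomial growth has mean zero on every equator.

Suppose $\int_{B_R}\psi^2\lesssim R^N$ for all $R\ge1$. Let $\chi$ be a cutoff at scale $R$. Then
$$\sum Q_j(\chi\psi)=\int\psi^2|\nabla\chi|^2\lesssim R^{N-2}.$$
The equatorial measure decays exponentially along the wings. So the means $m_j$ of $\chi\psi$ satisfy $\sum m_j^2\lesssim R^{N-2}$. Hence $\sum Q_j(\chi\psi-m_j)\lesssim R^{N-1}$.

Apply (7.1), with minimizers $\mathbf a_j$. By compactness and unique continuation, $|\mathbf a_{j+1}-\mathbf a_j|$ is bounded by the two remainders wherever $\chi=1$. If $\mathsf T$ denotes the period translation, it follows that
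$$\int_{B_R}(\mathsf T\psi-\psi)^2\lesssim R^{N-1}.$$
Iterating, some power of $\mathsf T-1$ annihilates $\psi$. The growth near the axis forces $(\mathsf T-1)^2\psi=0$.

Thus $(\mathsf T-1)\psi$ is periodic with finite energy on each cell. It descends to a first eigenfunction of the sphere, so it is linear in $\nu$. It is square integrable on each cell, so it is a multiple of $\nu_x$. Subtracting a multiple of $X\cdot\nu$ makes $\psi$ periodic, hence linear in $\nu$. ∎

### Decomposition along the chain

Let the sequence be uniform. Integrating in the variable $d$,
$$\int\tau=o(\sqrt\ell),\qquad\int_{d>R\ell}\tau^2\lesssim(R^{-c}+o(1))\,\ell. \tag{7.2}$$
Interior estimates give $|H|\le o(\sqrt\ell)/d$.

Let $V_0=K$. Let $V_1,V_2$ be the basis of $\operatorname{span}(n_1,n_2)$ dual to $n_1,n_2$. Put $v_i=V_i\cdot\nu$ and $v=(v_0,v_1,v_2)$, so that $|v|\gtrsim1$. On the wings of $S_j$ we have $v_j=\pm1+O(\tau)$, and the other two components are $O(\tau)$.

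Let $\pi:\Sigma\to S^2$ be the normalized linear projection that is an isometry on both $S_j$. We pull back functions on $S^2$ by $\pi$. Those used below are smooth, or are piecewise affine in $s$ near the chain, so their integrals over $\Sigma$ and $S^2$ obey the same bounds.

Since $\nu\times*d\nu=\pm d\nu+O(H)$, there are smooth vector-valued functions $P_{ij}(X)$ with
$$[v_i,v_j]=P_{ij}\cdot d\nu+O(\tau+|H|). \tag{7.3}$$
Let $a$ be a function on $S^2$ and $\varpi$ a 1-form that is closed on its support. Then
$$\Big|\int_\Sigma a\,\varpi\wedge P_{ij}\cdot d\nu\Big|\lesssim\int\tau\,(|a|+|\nabla a|)\,|\varpi|. \tag{7.4}$$
To see this, integrate by parts to get $\int\nu\cdot d(aP_{ij})\wedge\varpi$. Up to the stated error this is $\sum_k\int_{S_k}n_k\cdot d(aP_{ij})\wedge\varpi$, which vanishes by Stokes' theorem.

Let $\psi$ be a Lipschitz function on $\Sigma$. At each node let $\Gamma_p=\Sigma\cap\{s=s(p)\}\cap B_\ell(p)$. Define $\mathbf a_p\in\mathbb R^3$ by requiring that $\psi_p=\psi-\mathbf a_p\cdot v$ satisfy $\int_{\Gamma_p}\psi_pv=0$. Let $\bar a(s)$ be the piecewise affine interpolation of the $\mathbf a_p$.

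Fix a large $L$, and a cutoff $k$ on $S^2$ that equals 1 near $C$ and 0 near the poles. Define functions $a=(a_0,a_\perp)$, $a_\perp=(a_1,a_2)$, on $S^2$ as follows.

- Put $a_0=k\bar a_0(s)$.
- For $d\le L\ell$ put $a_\perp=\bar a_\perp(s)$.
- For $d\ge2L\ell$ determine $a_\perp$ by requiring $\psi=a\cdot v$ at both preimages under $\pi$.
- Interpolate with a cutoff in between.

Then $\psi=a\cdot v+u$, with $u$ supported in $d\le2L\ell$. Put
$$e_p^2=\int_{B_{4L\ell}(p)}|\nabla\psi_p|^2+\ell^{-2}\psi_p^2,$$
$$\mathcal N^2=\sum_pe_p^2+\ell\|\bar a_0\|_{L^2(C)}^2,\qquad\mathcal M^2=\mathcal N^2+\|a_\perp\|_{H^1(S^2)}^2 .$$
We have $|\mathbf a_{p+1}-\mathbf a_p|\lesssim e_p+e_{p+1}$ and $\|\nabla u\|_2+\|u/\ell\|_2\lesssim\mathcal N$. The trace theorem bounds $a_\perp$ by $C\mathcal M$ in $L^2$ of each meridian and each parallel. With Hardy's inequality this gives, for $\xi(s)$ affine between consecutive nodes,
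$$\begin{gathered}\sqrt\ell\,\|\bar a\|_{H^1(C)}+\|(a_\perp-k\bar a_\perp)/d\|_2\lesssim\mathcal M,\\ \|k\xi a_\perp\|_2+\|k\xi\psi\|_2\lesssim\mathcal M\|\xi\|_{L^2(C)},\qquad\|Ha\|_2+\|H\psi\|_2=o(\mathcal M).\end{gathered} \tag{7.5}$$
Below, $\chi(s)$ denotes a continuous function that is affine between consecutive nodes.

**Proposition 7.2.** *Let $\psi\not\equiv0$ and $\lambda\in\{0,2\}$. Put $\lambda_0=\lambda$ and $\lambda_1=\lambda_2=\lambda-2$. Suppose*
$$d[v_i,\psi]=(\lambda_iv_i\psi+\operatorname{div}F_i+\mathsf f_i)\,\mu,\qquad i=0,1,2, \tag{7.6}$$
*where $F=\sum_i(|F_i|+|\mathsf f_i|)$ satisfies, uniformly in $\chi$,*
$$\|F\|_2=o(\mathcal M),\qquad\int kF(|\chi|+|\chi'|)+|\nabla k|F|\chi|=o(\sqrt\ell\,\mathcal M)\|\chi\|_{H^1}. \tag{7.7}$$
*Then $(\sqrt\ell\,\bar a_0,a_1,a_2)/\mathcal M$ subconverges weakly in $H^1$ to a* nonzero *triple $(b_0,b_1,b_2)$ with*
$$b_0''+\tfrac\lambda2b_0=0\ \text{ on }C,\qquad\Delta b_j=(\lambda-2)b_j\ \text{ on }S^2\quad(j=1,2).$$

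*Proof.* Let $U_p$ be the sector of $\Sigma$ between the slices through $p$ and $p+1$.

*Step 1: at the scale of a handle.* We have
$$\Delta\nu=-|A|^2\nu-2\nabla H+2HX. \tag{7.8}$$
So on $B_{R\ell}(p)$ the scale-invariant $H^{-1}$-norm $\mathsf r_p$ of the forms $d[v_i,\psi_p]$ satisfies
$$\mathsf r_p\le C_R\big(\|F\|_2+\ell\|\psi\|_2+|\mathbf a_p|(\|H\|_2+\ell^2)\big),$$
with norms taken over that ball. By (7.5), $\sum\mathsf r_p^2=o(\mathcal M^2)$.

Let $R\to\infty$ and $\eta\to0$ so slowly that the numbers
$$m_p=e_p^2+\int_{U_p}|\nabla a_\perp|^2+\eta^{-1}\mathsf r_p^2$$
have sum $O(\mathcal M^2)$. Put $\hat m_p=\sum_qm_q(1+|p-q|)^{-3/2}$, where $|p-q|$ is the cyclic distance of the indices. Then $\sum\hat m_p\lesssim\mathcal M^2$.

Along any sequence of nodes, the rescalings of $\psi_p/\sqrt{\hat m_p}$ subconverge strongly in $H^1_{\rm loc}$ to a Jacobi field on the Scherk surface. The limit has polynomial growth and finite energy on each cell, and is $O(|x|^{5/4})$ near the axis. So Lemma 7.1 applies.

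The normalizations on $\Gamma_p$ and $\Gamma_{p+1}$ determine the constants in that lemma from $D_p=\bar a_0(p+1)-\bar a_0(p)$. In particular the coefficient of the dilation field is $D_p/\ell$. Hence, uniformly in $p$,
$$e_p\lesssim|D_p|+o(\sqrt{\hat m_p}). \tag{7.9}$$
Moreover, for fixed $R$, the flux of $[v_0,\psi_p]$ through the slices of $U_p\cap\{d<R\ell\}$ has average
$$-2\kappa D_p\,(1+o_{R\to\infty}(1))+o(\sqrt{\hat m_p}). \tag{7.10}$$

*Step 2: along the chain.* Test (7.6) for $i=0$ with $k\chi$. Call a term negligible if it is $o(\sqrt\ell\mathcal M)\|\chi\|_{H^1}$. The terms with $F$ or $\nabla k$ are negligible.

By (7.3), on $U_p$ we have
$$[v_0,\psi]=\Omega_p+\sum_{j=1,2}\mathbf a_{p,j}P_{0j}\cdot d\nu+O\big(|a_\perp|(\tau+|H|)\big),$$
where
$$\Omega_p=[v_0,u]+v_0\sum_iv_i*da_i+\sum_{j=1,2}(a_j-\mathbf a_{p,j})P_{0j}\cdot d\nu .$$
The $O$-term is negligible by (7.2), (7.5) and the trace bounds. By (7.4), $\int_{U_p}k\,ds\wedge P_{0j}\cdot d\nu=o(\ell^{3/2})$. Since $\|\bar a_\perp\|_{L^2(C)}\lesssim\mathcal M$, the middle term is negligible too.

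For $d>R\ell$,
$$|\Omega_p|\lesssim\tau^2|\nabla a_0|+\tau\big(|\nabla a_\perp|+|a_\perp-\mathbf a_{p,\perp}|/d\big).$$
By (7.2) and (7.5), this region is negligible as $R\to\infty$. For $d<R\ell$, the form $\Omega_p$ differs from $[v_0,\psi_p]$ by $o(1)|a-\mathbf a_p|/\ell$, so (7.10) applies.

Finally, $\int k\chi v_0\psi=\kappa\ell\int_C\chi\bar a_0$ up to a negligible term. Altogether
$$\ell\int_C\big(2\bar a_0'\chi'-\lambda\bar a_0\chi\big)=o(\sqrt\ell\mathcal M)\|\chi\|_{H^1}. \tag{7.11}$$

*Step 3: on the wings.* Test (7.6) for $j=1,2$ with a function $\phi$ on $S^2$, either smooth or equal to $a_j$. Expand
$$[v_j,\psi]=[v_j,u]+\sum_i\big(v_jv_i*da_i+a_i[v_j,v_i]\big).$$
By (7.3) and (7.4),
$$\Big|\int_{S^2}\nabla a_j\cdot\nabla\phi+(\lambda-2)a_j\phi\Big|\le C\int\mathcal R\,(|\phi|+|\nabla\phi|), \tag{7.12}$$
where $C$ is independent of $L$ and
$$\mathcal R=\tau(|a|+|\nabla a|)+|Ha|+|\nabla u|+|u|/\ell+F .$$
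By (7.2) and (7.5),
$$\|\mathcal R\|_1=o(\mathcal M),\qquad\|\mathcal R\|_2\le C_L\mathcal N+(CL^{-1/2}+o(1))\mathcal M .$$

*Conclusion.* The limit equations follow from (7.11) and (7.12). Suppose all three limits vanish. Then (7.11) with $\chi=\bar a_0$ gives $\sum D_p^2=o(\mathcal M^2)$. By (7.9), $\mathcal N=o(\mathcal M)$. Now (7.12) with $\phi=a_j$ gives $\mathcal M^2\le(CL^{-1/2}+o(1))\mathcal M^2$. This is false for large $L$. ∎

## 8. Identification of the surface

**Proposition 8.1.** *The surfaces of a uniform sequence are eventually minimal.*

*Proof.* Suppose $\psi=H\not\equiv0$. The Willmore equation and (7.8) give (7.6) with $\lambda=2$, $F_i=H^2V_i^\top$ and $\mathsf f_i=0$. These are the conservation laws of Rivière [Ri]. Condition (7.7) follows from (7.5) and $\|H\|_2=o(\sqrt\ell)$.

By Proposition 7.2, $b_1$ and $b_2$ are constants and $b_0$ is a combination of $\cos s$ and $\sin s$. Now use $\int H\nu=0$ from (2.3). Its components along $V_1,V_2$, divided by $\mathcal M$, give $\int b_j=0$.

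The first two coordinates of $\nu$ are $O(\tau)$ on the wings. On the handles they equal $v_0(-\sin s,\cos s)+o(1)$. So the first two components of $\int H\nu=0$, divided by $\sqrt\ell\mathcal M$, give $\int b_0e^{is}=0$. All three limits vanish, a contradiction. ∎

Let $R_\theta$ be the rotation generated by $K$.

**Proposition 8.2.** *The surfaces of a uniform sequence are eventually invariant under $R_{2\pi/m}$.*

*Proof.* They are minimal by Proposition 8.1. For $\theta=(1+o(1))\ell$, the surface $R_\theta\Sigma$ is a normal graph over $\Sigma$ of height $o(\ell)$ and gradient $o(\ell)/d$. We reparametrize it so that the nonlinear terms satisfy (7.7).

Given vectors $\mathbf a_p=o(\ell)$, let $\tilde a$ be $k$ times the average of $\bar a$ over the interval of radius $(d-L\ell)_+$ about $s$. Determine a small function $\tilde u$ by
$$\frac{X+\Xi}{|X+\Xi|}\in R_\theta\Sigma,\qquad\Xi=\sum_i\tilde a_iV_i+\tilde u\,\nu .$$
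On $\Gamma_p$, the function $\tilde u$ depends only on $\mathbf a_p$. By the implicit function theorem we can choose each $\mathbf a_p$ so that $\int_{\Gamma_p}\tilde u\,v=0$. Then the $\mathbf a_p$ are exactly the coefficients that §7 assigns to $\psi=\Xi\cdot\nu$.

Since $\mathbf a_{p,0}=\theta-\ell+o(\ell)$, we can choose $\theta$ so that $\bar a_0$ vanishes at one node. Suppose $R_\theta\Sigma\ne\Sigma$, so that $\psi\not\equiv0$.

Both surfaces satisfy $\Delta X+2X=0$ in their own metrics. Subtract these equations in divergence form. The linear part of the difference is $(\Delta\psi+|A|^2\psi+2\psi)\nu$. Pairing with $V_i$ gives (7.6) with $\lambda=0$ and $F\lesssim|\Xi|^2+|\nabla\Xi|^2$.

We have two bounds:
$$|\Xi|+|\nabla\Xi|\le o(\ell)/d,\qquad|\Xi|+|\nabla\Xi|\lesssim G_0(s)+G_1 .$$
Here $G_0$ is $\sup|\bar a|$ plus the maximal function of $\bar a'$, and
$$G_1=|\nabla u|+|u|/\ell+|a_\perp|+|\nabla a_\perp|+|a_\perp-k\bar a_\perp|/d .$$
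The second bound follows from $\tilde u=u+(a-\tilde a)\cdot v$. By (7.5), $\sqrt\ell\|G_0\|_{L^2(C)}+\|G_1\|_2\lesssim\mathcal M$. Thus
$$F\lesssim\min\big(G_0,o(\ell)/d\big)^2+G_1\,o(\ell)/d .$$
The first term has integral $o(\ell)G_0$ in the variable $d$. With Cauchy–Schwarz this gives (7.7).

By Proposition 7.2, $b_0$ is constant and $b_1,b_2$ are linear. Our choice of $\theta$ gives $b_0=0$. Both $\Sigma$ and $R_\theta\Sigma$ satisfy (6.1) with the same spheres. Subtracting gives $\int\eta_*b_jX=0$, so $b_j=0$. This is a contradiction.

Hence $R_\theta\Sigma=\Sigma$. This rotation moves each of the $m$ handles to the next, and no smaller positive angle preserves the chain. So $\theta=2\pi/m$. ∎

**Proposition 8.3.** *Two uniform sequences with the same genera are eventually congruent.*

*Proof.* We may assume both are minimal and invariant under the same $R_{2\pi/m}$. Let $K'=x_3\partial_4-x_4\partial_3$. Each wing is a disc, so the flux of $K'$ through its boundary is zero. By invariance, *the flux of $K'$ through one period of each wing is zero.*

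If the chain were at distance $t\gg\ell$ from $C$, one of these four fluxes would be comparable to $t\ell$. So $t=O(\ell)$. In the limiting Scherk surface, the plane of each wing must then contain the limit line of $C$. By (2.1), $\varphi=\pi/4$ and this line is the axis.

After rotations generated by $K$ and $K'$, both sequences have the same Scherk limit. Write the second surface as the normal graph of $\psi$ over the first. Adjust the two rotations so that $\psi$ vanishes at two points of a handle where the vectors $(\nu_x,K'\cdot\nu)$ are independent.

Outside $d<L\ell$, each wing is a graph $\arg(x_3+ix_4)=\vartheta(x_1,x_2)$. The equation for $\vartheta$ involves only its derivatives, so differences of solutions obey the maximum principle. Hence
$$|\psi|\lesssim(d/\ell)\sup_{d\le2L\ell}|\psi| .$$
Suppose $\psi\not\equiv0$. After normalization it converges to a nonzero periodic Jacobi field $\psi_\infty$ of at most linear growth. On the $k$-th wing, $\psi_\infty=c_k+c_k'|X'|+o(1)$. Linearizing the four flux conditions gives $c_k=0$.

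Green's formula with $\nu_y$ and $\nu_z$ shows that opposite wings have equal slopes $c_k'$. The field $K'\cdot\nu$ has alternating slopes and zero constant terms. By (2.1), the field $\psi_\varphi$ obtained by varying the angle is $2-|X'|+o(1)$ on all four wings. Bounded periodic Jacobi fields are linear in $\nu$. So
$$\psi_\infty=\mathbf a\cdot\nu+b\,K'\cdot\nu+b'\psi_\varphi .$$
The constant terms are $\mathbf a\cdot\nu_k+2b'$, and the limit normals $\nu_k$ are opposite on opposite wings. Hence $b'=0$ and $\mathbf a$ is parallel to the axis. The two normalizing points now give $\psi_\infty=0$, a contradiction. ∎

**Proof of Theorems 1 and 2.** The Lawson surfaces are balanced and admissible for large $g$, with $(g+1)\delta\to4\pi\log2$. By Proposition 5.4, every subsequential limit consists of two distinct spheres. By Proposition 6.1, every such subsequence is uniform.

Suppose Theorem 1 fails for a sequence $g\to\infty$. Then there are minimizers $\Sigma$ of these genera that are not Möbius images of $\xi_{1,g}$. They are admissible and satisfy $\liminf(g+1)\delta\ge4\pi\log2$. Balance them by Lemma 2.3. By Proposition 5.4 they subconverge to two distinct great spheres, and by Proposition 6.1 they are uniform. By Proposition 8.3 they are eventually congruent to $\xi_{1,g}$, a contradiction.

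The same three propositions apply to any sequence of minimal surfaces with $g\to\infty$ and $g\delta\ge c$. This proves Theorem 2. ∎
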